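# Influx from zero: determinantal correlations and all solutions of the infinite multiplicative log-gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mirsajjadi proved that the edge limit of Brownian motion on $\mathrm{GL}_N(\mathbb C)$ is determinantal and solves an infinite system of SDEs with logarithmic interaction. We classify all solutions of that system, for every $\beta>0$. Each solution has an *influx*, the mass entering from the origin. Every nondecreasing adapted influx occurs, and it determines the solution pathwise. At $\beta=2$, every solution with deterministic influx is determinantal. A single formula gives the extended kernels of all these solutions and of the Rider–Valkó and Hua–Pickrell limits, from every initial state.

## 1. Introduction

We study the system
$$dx_i=x_i\,dB_i+\frac\theta2x_i\,dt+\frac\beta2\sum_{j\ne i}f(x_i,x_j)\,dt,\qquad f(x,y)=\frac{xy}{x-y},\tag{1}$$
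where $\theta\in\mathbb R$, $\beta>0$, and the $B_i$ are independent Brownian motions.

Write $\mathbb R^*=\mathbb R\setminus\{0\}$ and $\|\cdot\|$ for the $\ell^2$ norm. The Laguerre–Pólya class $\mathcal{LP}$ consists of the locally uniform limits of real-rooted polynomials equal to $1$ at $0$. Every $g\in\mathcal{LP}$ satisfies $|g|\ge1$ on $\mathrm i\mathbb R$.

### Known results

Three limits of matrix diffusions at $\beta=2$ are studied in [AM24, AM26].

* **The GL limit.** The rescaled squared singular values of Brownian motion on $\mathrm{GL}_N(\mathbb C)$ solve the $N$-particle version of (1). Suppose the initial coordinates converge to $(x_i)$ and their sum converges to $\sum x_i+\mathfrak d$, with $\mathfrak d\ge0$. Then the paths converge in law [AM26, Theorem 1.4].
* **The Rider–Valkó limit.** The same holds when each particle has the extra drift $dt/(2N)$ [AM24, Theorem 1.3].
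* **The Hua–Pickrell limit.** This model has particles of both signs and a parameter $\mathfrak s\in\mathbb C$. Its rescaled reverse characteristic polynomials converge to a Markov process $\mathfrak{hp}_t$ on $\mathcal{LP}$, which may start anywhere [AM26, Theorem 1.6].

Mirsajjadi [M, Theorems 1.3, 1.4] proved that the GL limit is determinantal from every initial state and found its extended kernel. This extends Ahn's result [Ah] for the identity matrix. By [M, Theorem 1.6], this limit solves (1), with an improper drift integral at time $0$. The determinantal structure of the other two limits is left open in [M]. For the Rider–Valkó limit the problem was already stated in [AM24, §1.1].

System (1) has many solutions from the same initial point [AM24, Theorem 1.4]. Assiotis and Li [AL, Theorem 1.2] proved uniqueness in law for the equations satisfied by the entire functions of the three limits. To my knowledge, no uniqueness theorem for (1) itself is known. The papers [AM26, M, AL] suggest looking for one among "rigid" paths.

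### New results

Set $f(x,y)=0$ if $xy=0$, and $f(x,x)=+\infty$ if $x>0$. We work with a filtration that satisfies the usual conditions and for which the $B_i$ are Brownian motions.

A **solution** is a sequence of continuous adapted processes $x_1\ge x_2\ge\dots\ge0$, with deterministic $x(0)\in\ell^1$, that has the following property. Almost surely, on every interval $[s,t]\subset(0,\infty)$, each $\sum_{j\ne i}|f(x_i,x_j)|$ is integrable and (1) holds in integrated form. We assume no moment or rigidity condition.

The mass passed to the top $n$ particles by the others is
$$J_n(t)=\frac\beta2\int_0^t\sum_{i\le n<j}f(x_i,x_j)\,ds .$$

**Theorem 1 (all solutions).** *Let $\beta>0$ and $\theta\in\mathbb R$.*

**(a)** *For every solution, the drift is absolutely integrable at time $0$. Almost surely, the **influx** $A(t)=\lim_nJ_n(t)$ exists and is finite for all $t$. It is adapted, nondecreasing and left-continuous, with $A(0)=0$. The mass $S=\sum_ix_i$ satisfies*
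$$S(t)=S(0)+A(t)+\sum_i\int_0^tx_i\,dB_i+\frac\theta2\int_0^tS\,ds.\tag{2}$$

**(b)** *Let $x,x'$ be solutions with the same Brownian motions, and put $\rho=S(0)+A-S'(0)-A'$. Then, with $C=C(\beta,\theta)$,*
$$\mathbb E\|x(t)-x'(t)\|^2\le e^{Ct}\Big(\|x(0)-x'(0)\|^2+C\,\mathbb E\int_0^t\rho^2ds\Big).$$
*In particular, the initial point and the influx determine the solution pathwise.*

**(c)** *For every ordered nonnegative $x(0)\in\ell^1$ and every finite adapted nondecreasing left-continuous $A$ with $A(0)=0$, there is a solution with influx $A$. It is adapted to the augmented filtration of $(B,A)$.*

**(d)** *At $\beta=2$, the GL limit is the solution with $A(t)=\mathfrak d\mathbf 1_{t>0}$. The Rider–Valkó limit is the solution with $A(t)=\mathfrak d\mathbf 1_{t>0}+t/2$.*

**(e)** *For every solution and every $t$, in probability,*
$$A(t)=\lim_{\lambda\to\infty}\frac{\beta\lambda}4\int_0^t\Big(\sum_i\frac{x_i}{1+\lambda x_i}\Big)^2ds .$$
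*Two solutions with the same initial point and Brownian motions coincide on $[0,T]$ if $\sup_{[0,T]}|x_n-x_n'|/(x_n+n^{-2})\to0$ almost surely.*

We now define the kernel. Its data are $\theta\in\mathbb R$, $\varphi\in\mathcal{LP}$, $q\ge0$, and a deterministic real Radon measure $dA$ on $[0,\infty)$, with $A(t)=dA([0,t))$. Put $m=(\theta-1)/2$ and
$$R_g(z,w)=\frac{1-g(z)/g(w)}{z-w}.$$
Let $s,t>0$, $z\in\mathbb R^*$ and $w\in\mathrm i(0,\infty)$. With independent standard Brownian motions $X,X'$, set
$$Z_r=z\,e^{\mathrm iX_{s-r}+m(s-r)}\quad(0\le r\le s),\qquad W_r=w\,e^{X'_{t-r}+m(t-r)}\quad(0\le r\le t).$$
For $r\le s\wedge t$, set
$$\mathcal E_r=\frac{W_r}w\exp\Big(\int_{[r,t)}W\,dA-\int_{[r,s)}Z\,dA+\frac q2\int_r^tW_p^2\,dp-\frac q2\int_r^sZ_p^2\,dp\Big).$$
Let $\bar{\mathcal E}_r=\mathcal E_r\int_0^1e^{p\,dA(\{r\})(Z_r-W_r)}dp$, which equals $\mathcal E_r$ except at atoms of $dA$. Define
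$$G(s,z;t,w)=\mathbb E\Big[\mathcal E_0R_\varphi(Z_0,W_0)+\int_{[0,s\wedge t)}\bar{\mathcal E}_r\Big(dA(r)+\frac q2(Z_r+W_r)\,dr\Big)-\mathbf 1_{s<t}\frac{\mathcal E_s}{z-W_s}\Big].\tag{3}$$
The exponential in $\mathcal E_r$ is bounded, because $Z$ is bounded and $W$ is imaginary.

**Theorem 2 (correlations).**

**(a)** *The function $v\mapsto G(s,z;t,\mathrm ie^v)$ extends to an entire function. Define $G$ at $w=y\in\mathbb R^*$ by continuation through the upper half-plane. Then*
$$K(s,z;t,y)=\frac1\pi\operatorname{Im}G(s,z;t,y)$$
*is continuous in $(z,y)$.*

**(b)** *Let $x$ be any solution of (1) with $\beta=2$ and deterministic influx $A$. For every finite $\mathcal T\subset(0,\infty)$, the points $(t,1/x_i(t))$ with $t\in\mathcal T$ and $x_i(t)>0$ form a determinantal process. Its kernel is $K$, with $\varphi(z)=\prod_i(1-x_i(0)z)$ and $q=0$.*

**(c)** *For every $\mathfrak s\in\mathbb C$ and every initial state $\varphi\in\mathcal{LP}$, the zeros of $\mathfrak{hp}_{t/2}$, $t\in\mathcal T$, form a determinantal process. Its kernel is $K$, with $\theta=-2\operatorname{Re}\mathfrak s$, $A(t)=t\operatorname{Im}\mathfrak s$ and $q=1$.*

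Kernels refer to counting measure on $\mathcal T$ times Lebesgue measure. Since $R_{gh}=R_g\,h(z)/h(w)+R_h$, an atom $\mathfrak d$ of $dA$ at time $0$ can be moved into $\varphi$ as a factor $e^{-\mathfrak dz}$. After this, the three limits correspond to the following data.

| Limit | $A(t)$ | $q$ |
|---|---|---|
| GL (the case of [M]) | $0$ | $0$ |
| Rider–Valkó | $t/2$ | $0$ |
| Hua–Pickrell | $t\operatorname{Im}\mathfrak s$ | $1$ |

In the first case, (3) is a double Gaussian integral. I do not treat the Gibbs properties also asked for in [M], and I do not prove rigidity estimates.

**Credit for ideas.** Theorem 1 has a PDE analogue: Rodríguez and Vázquez [RV] made singular fast diffusion well posed by prescribing the flux at infinity. Uniqueness by monotonicity is classical for Dyson's model, and the local time argument in §3 follows [CL]. Section 4 adapts the proof in [TW] of the Eynard–Mehta theorem. Inverting a semigroup on polynomials, by imaginary Brownian motion or otherwise, appears in [KT, As]. Theorem 2(c) uses the duality of [AL].

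## 2. Influx and uniqueness

### Proof of Theorem 1(a)

Put $S_n=\sum_{i\le n}x_i$ and $M_n=\sum_{i\le n}\int_0^\cdot x_i\,dB_i$. Antisymmetry of $f$ gives
$$S_n(t)=S_n(0)+J_n(t)+M_n(t)+\frac\theta2\int_0^tS_n\,ds.\tag{4}$$
This identity holds first on $[s,t]$ with $s>0$. It extends to $s=0$ by monotone convergence, since the integrand of $J_n$ is nonnegative. Thus $J_n$ is finite. Each term of the drift of $x_i$ occurs, up to sign, in $J_{i-1}$ or $J_i$. Hence the drift is absolutely integrable at $0$.

Since $f(x_1,x_j)\ge x_j$, Fubini's theorem shows that $S(T)<\infty$ almost surely, for almost every $T$. Fix such a $T$. The martingale $N_n=\int dM_n/(1+S_n)$ has bracket at most $T$ on $[0,T]$. Itô's formula and $dJ_n\ge0$ give
$$\sup_{t\le T}\log(1+S_n(t))\le\log(1+S(T))+\tfrac12(1+|\theta|)T+2\sup_{t\le T}|N_n(t)|.$$
By Doob's inequality and Fatou's lemma, the last term has a finite $\liminf$ as $n\to\infty$. The left side increases with $n$. Therefore $S^*=\sup_{t\le T}S(t)$ is finite, and $x_n\le S^*/n$ on $[0,T]$.

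It follows that $M=\sum_i\int x_i\,dB_i$ is a continuous local martingale, with $\langle M-M_n\rangle_T\le T(S^*)^2/n$. The exponential martingale inequality and the Borel–Cantelli lemma give $M_n\to M$ uniformly on $[0,T]$, almost surely.

Letting $n\to\infty$ in (4) proves that $A$ exists and that (2) holds. As a limit of the $J_n$, it is adapted and nondecreasing. The function $S=\sup_nS_n$ is lower semicontinuous, so by (2) the same is true of $A$. A nondecreasing lower semicontinuous function is left-continuous. ∎

**Lemma 3.** *Let $x$ be a solution. Let $c_i$ be bounded measurable functions on $[0,T]$, possibly random, with $\sup_t|c_i(t)|\to0$ as $i\to\infty$. Then*
$$\int_0^T\sum_{i\le n<j}|c_i|\,f(x_i,x_j)\,dt\longrightarrow0 .$$

*Proof.* Fix $k$. The terms with $i\le k$ tend to $0$ by dominated convergence. The other terms contribute at most $\frac2\beta J_n(T)\sup_{i>k}\sup_t|c_i(t)|$, and $J_n(T)$ is bounded in $n$. Now let $k\to\infty$. ∎

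### Stability

We also need finite systems to which mass is added. A **fed system** is an ordered nonnegative càdlàg adapted process that has finitely many nonzero coordinates on each bounded time interval and satisfies (1), in the sense above, with extra terms $dI_i$. The $I_i$ are adapted, càdlàg and nondecreasing, with $I_i(0)=0$. For a fed system put
$$A=\sum_iI_i,\qquad D(t)=\sum_i\int_{(0,t]}\big(x_i(s-)+x_i(s)\big)\,dI_i(s).$$
Then (4) holds with the extra term $\sum_{i\le n}I_i$. So the drift is integrable at $0$, (2) holds, and Lemma 3 is trivial. For a solution put $D=0$.

**Lemma 4.** *Let each of $x,x'$ be a solution or a fed system, with the same Brownian motions. Put $\rho=S(0)+A-S'(0)-A'$ and*
$$H(t)=\|x(0)-x'(0)\|^2+C\int_0^t\rho^2ds+D(t)+D'(t),$$
*for a suitable $C=C(\beta,\theta)$. Then, for all $\varepsilon,\eta>0$,*
$$\mathbb P\Big(\sup_{t\le T}\|x(t)-x'(t)\|^2>\varepsilon\Big)\le\mathbb P(H(T)>\eta)+e^{CT}\eta/\varepsilon.$$

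*Proof of Lemma 4 and Theorem 1(b).* Put $u_i=x_i-x_i'$ and $g_{ij}=f(x_i,x_j)-f(x_i',x_j')$. When $x_i>x_j$ and $x_i'>x_j'$, direct expansion gives the key identity
$$(u_i-u_j)\,g_{ij}=u_iu_j-\frac{(x_ix_j'-x_jx_i')^2}{(x_i-x_j)(x_i'-x_j')}.\tag{5}$$
If either pair is $(0,0)$, the left side equals $u_iu_j$. For $i<j$ these cases cover almost every time. Hence, almost everywhere,
$$\sum_{i<j\le n}(u_i-u_j)g_{ij}\le\sum_{i<j\le n}u_iu_j\le\tfrac12(S_n-S_n')^2 .$$

Apply Itô's formula to $\sum_{i\le n}u_i^2$. The drift is
$$(1+\theta)\sum_{i\le n}u_i^2+\beta\sum_{i<j\le n}(u_i-u_j)g_{ij}+\beta\sum_{i\le n<j}u_ig_{ij}.$$
The integral of the last sum tends to $0$ by Lemma 3. Feeding contributes $\sum_{i\le n}\int(u_i(s-)+u_i(s))\,d(I_i-I_i')$. This is at most $D+D'$, because the cross terms are nonpositive. Letting $n\to\infty$ gives
$$\|u(t)\|^2\le\|u(0)\|^2+D(t)+D'(t)+2\sum_i\int_0^tu_i^2\,dB_i+\int_0^t\Big[(1+\theta)\|u\|^2+\frac\beta2(S-S')^2\Big]ds .$$

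By (2), the process $N=S-S'-\rho$ starts at $0$ and satisfies $dN=\sum_iu_i\,dB_i+\frac\theta2(N+\rho)\,dt$. Thus $\Lambda=\|u\|^2+N^2$ satisfies
$$\Lambda(t)\le H(t)+C\int_0^t\Lambda\,ds+L(t),$$
where $L$ is a continuous local martingale with $L(0)=0$. For two solutions $\Lambda$ is continuous. Localization, Gronwall's lemma and Fatou's lemma then give Theorem 1(b).

In general, let $\sigma=\inf\{t:H(t)>\eta\}$ and
$$\tilde\Lambda(t)=\eta+C\int_0^{t\wedge\sigma}\Lambda\,ds+L(t\wedge\sigma).$$
Then $\tilde\Lambda\ge\Lambda$ before $\sigma$, so $e^{-Ct}\tilde\Lambda$ is a nonnegative continuous supermartingale. On $\{H(T)\le\eta\}$ we have $\Lambda\le\tilde\Lambda$ throughout $[0,T]$. The maximal inequality proves the lemma. ∎

### Proof of Theorem 1(e)

Let $\phi(x)=\lambda^{-1}\log(1+\lambda x)$ and put
$$F=\sum_i\phi(x_i),\qquad y_i=\frac{x_i}{1+\lambda x_i},\qquad Y=\sum_iy_i .$$
We have $f(x_i,x_j)(\phi'(x_i)-\phi'(x_j))=-\lambda y_iy_j$ and $x_i^2\phi''(x_i)=-\lambda y_i^2$.

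Apply Itô's formula to $\sum_{i\le n}\phi(x_i)$. By Lemma 3 with $c_i=\phi'(x_i)-1$, the pairs $i\le n<j$ contribute $J_n+o(1)$. Therefore
$$F(t)=F(0)+A(t)+\sum_i\int_0^ty_i\,dB_i+\int_0^t\Big[\frac\theta2Y-\frac{\beta\lambda}4Y^2-\frac{(2-\beta)\lambda}4\sum_iy_i^2\Big]ds.\tag{6}$$
Each of $\phi(x_i)$, $y_i$ and $\lambda y_i^2$ is at most $x_i$ and tends to $0$ as $\lambda\to\infty$. Dominated convergence, applied also to the bracket of the martingale, proves the formula for $A$.

For the last assertion, fix $\varepsilon>0$. For all $n$ beyond some random $n_0$, we have $x_n'\le(1+\varepsilon)x_n+\varepsilon n^{-2}$ on $[0,T]$. The function $x/(1+\lambda x)$ is increasing and concave and vanishes at $0$. Hence
$$\sqrt\lambda\,Y'\le\frac{n_0}{\sqrt\lambda}+(1+\varepsilon)\sqrt\lambda\,Y+\frac\pi2\sqrt\varepsilon .$$
Take norms in $L^2[0,t]$, let $\lambda\to\infty$, and then let $\varepsilon\to0$. This gives $A'(t)\le A(t)$ for $t\le T$. The hypothesis is symmetric in $x$ and $x'$, so $A=A'$ on $[0,T]$, and part (b) applies. ∎

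## 3. Existence

**Finite systems.** We use the following result of Cépa and Lépingle [CL]. For every $\beta>0$ and every ordered initial point, Dyson's equation $du_i=dB_i+\frac\beta2\sum_{j\ne i}dt/(u_i-u_j)$ has an ordered solution whose interaction terms are absolutely integrable. For $\beta\ge1$, particles that start apart never collide.

In the coordinates $u_i=\log x_i$, the finite version of (1) has pair interaction $1/(e^{u}-1)$. This differs from $1/u$ by a bounded function. Girsanov's theorem therefore gives weak solutions from every finite positive configuration. By Lemma 4 and the Yamada–Watanabe theorem, they are strong.

### Proof of Theorem 1(c)

**Step 1: approximation.** For each $n$, take a deterministic grid $0=\tau_0<\tau_1<\cdots$ tending to infinity, with mesh at most $1/n$. Take finite configurations $x^n(0)\to x(0)$ in $\ell^1$.

Between grid points, let $x^n$ follow the finite system. At $\tau_k$, $k\ge1$, insert finitely many particles of size at most $1/n$ and total mass $A(\tau_k)-A(\tau_{k-1})$, and reorder. Insertion can only increase the ordered coordinates, so $x^n$ is a fed system.

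We have $A^n\le A$, and $A^n\to A$ pointwise. Each jump of $D^n$ is the sum of the squares of the inserted sizes, so $D^n\le A/n$. By Lemma 4, $x^n$ converges in probability in $\ell^2$, locally uniformly in time, to some process $x$. The coordinates of $x^n$ jump by at most $1/n$, so those of $x$ are continuous.

**Step 2: no mass stays at $0$.** Inserting a particle of size $b$ raises $F$ by at most $b$. So (6) holds for $x^n$ with $\le$ in place of equality. For $\lambda\ge1$, its last integrand is at most $C-c\lambda Y^2$, with $c>0$ depending only on $\beta$.

Let $\sigma=T\wedge\inf\{t:A(t)>\kappa\}$. Since $F\ge0$, the local martingale in (6), stopped at $\sigma$, is bounded below. Taking expectations gives
$$\mathbb E\int_0^\sigma(Y^n)^2dt\le\frac{S^n(0)+\kappa+CT}{c\lambda}.$$
By Fatou's lemma, the corresponding bound holds for $x$.

Separate the indices with $\max(x_i^n,x_i)\le1/\lambda$ from the rest, and use the Cauchy–Schwarz inequality on the rest. This gives
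$$\|x^n-x\|_{\ell^1}\le2Y^n+2Y+\lambda\big(\|x^n\|+\|x\|\big)\|x^n-x\|.$$
Let $n$, then $\lambda$, then $\kappa$ tend to infinity. We obtain
$$\int_0^T\|x^n-x\|_{\ell^1}\,dt\to0\quad\text{in probability}.\tag{7}$$
Pass to a subsequence along which these convergences, and those of the stochastic integrals, hold almost surely.

**Step 3: the drift away from ties.** Define $S_k,M_k,J_k$ from $x$, and put
$$\hat J_k=S_k-S_k(0)-M_k-\frac\theta2\int_0^\cdot S_k\,ds,\qquad\hat J_0=J_0=0.$$
The continuous process $\hat J_k$ is the limit of $J_k^n+\sum_{i\le k}I_i^n$, so it is nondecreasing. The function $f$ is lower semicontinuous on $\{x\ge y\ge0\}$, so Fatou's lemma gives $J_k\le\hat J_k<\infty$. In particular, positive coordinates are tied only on a Lebesgue-null set of times.

Consider a compact interval on which $x_k>x_{k+1}$. For large $n$, insertions there do not affect the top $k$ coordinates. For the pairs $i\le k<j$ the gap is bounded below, so $|\partial_yf|\le C$ and $|\partial_xf|\le Cy^2$. By (7), the increments of $J_k^n$ on this interval converge to those of $J_k$. Thus
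$$d\hat J_k=dJ_k\quad\text{on }\{x_k>x_{k+1}\}.\tag{8}$$

**Step 4: ties.** Let $U\ge0$ be a continuous semimartingale with $\int_0^T\mathbf 1_{U>0}U^{-1}d\langle U\rangle<\infty$. By the occupation formula and right-continuity of local time in the space variable, its local time at $0$ vanishes. Tanaka's formula then shows that its finite variation part does not charge $\{U=0\}$.

This applies to $U=x_i$. It also applies to $U=x_i-x_{i+1}$, because
$$\frac{x_i^2+x_{i+1}^2}{U}=U+2f(x_i,x_{i+1}).$$
So $V_i=\hat J_i-\hat J_{i-1}$ satisfies $dV_i=0$ on $\{x_i=0\}$, and $dV_i=dV_{i+1}$ on $\{x_i=x_{i+1}\}$.

Split $\{x_k=x_{k+1}\}$ into countably many sets $E$ on which the block $\{i:x_i=x_k\}$ is fixed. There are two cases.

* The common value is positive and the block is $\{p,\dots,l\}$. Then $E$ is Lebesgue-null, so (8) gives $d\hat J_{p-1}=d\hat J_l=0$ on $E$. On $E$, the measures $dV_p,\dots,dV_l$ are equal and have sum zero, so they vanish.
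* The common value is $0$ and the block is $\{p,p+1,\dots\}$. On $E$, (8) gives $d\hat J_{p-1}=dJ_{p-1}=0$, and $dV_i=0$ for all $i\ge p$.

In both cases $d\hat J_k=0=dJ_k$ on $E$. Hence $\hat J_k=J_k$ for every $k$. Taking differences in $k$ shows that $x$ solves (1).

Finally, by (7), identity (2) for $x^n$ passes to the limit for almost every $t$. By part (a), the influx of $x$ equals $A$ almost everywhere. Both are left-continuous, so they are equal. ∎

### Proof of Theorem 1(d)

Both $N$-particle models are fed systems. The GL model has $A=D=0$. The Rider–Valkó model has $A(t)=t/2$ and $D(t)=N^{-1}\int_0^tS\,ds$, so $\mathbb ED(T)=O(1/N)$ by (2).

The initial points converge in $\ell^2$, since they converge coordinatewise and their $i$-th coordinates are at most $C/i$. Compare each model with the solution having the stated influx. For $t>0$, the function $\rho$ is the constant $S^N(0)-\sum x_i-\mathfrak d$, which tends to $0$. Lemma 4 gives convergence to that solution. ∎

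## 4. An exact kernel for finite systems with insertions

From now on $\beta=2$, and finite systems may have distinct particles of both signs. If $x_ix_j<0$, then $|f(x_i,x_j)/x_i|<1$. So in the coordinates $\log|x_i|$, the system is a pair of independent Dyson motions with a bounded extra drift. There are no collisions or sign changes. We call this the *free dynamics*.

The reciprocals $z_i=1/x_i$ satisfy
$$dz_i=-z_i\,dB_i+(1-\tfrac\theta2)z_i\,dt+z_i^2\sum_{j\ne i}\frac{dt}{z_i-z_j}.$$
This is the Doob transform, by the Vandermonde determinant $\Delta$, of independent particles with semigroup
$$\mathsf P_tg(z)=\mathbb E\,g(ze^{-X_t-mt}).$$
This semigroup does not depend on the number of particles. Let $p_t$ be its density. By the Karlin–McGregor formula, the free transition density is a constant multiple of
$$\det[p_t(z_i,z_j')]\,\Delta(z')/\Delta(z).\tag{9}$$
On polynomials, $\mathsf P_t^{-1}g(z)=\mathbb E\,g(ze^{\mathrm iX_t+mt})$, as one checks on monomials.

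Call a polynomial in $\mathcal{LP}$ *simple* if its zeros are simple. Such polynomials are dense in $\mathcal{LP}$. Fix a finite set $\mathcal T\subset(0,T)$, times $0=\tau_0<\dots<\tau_l<T$ outside $\mathcal T$, and simple polynomials $\psi_0,\dots,\psi_l$.

The **insertion process** $\Phi_t$ starts at $\psi_0$. The reciprocals of its zeros follow the free dynamics, and at each $\tau_k$, $k\ge1$, it is multiplied by $\psi_k$. By (9), it almost surely stays simple.

With $Z,W$ as in §1, define
$$\mathcal E^\psi_r=\frac{W_r}w\,\frac{\prod_{r<\tau_j<s}\psi_j(Z_{\tau_j})}{\prod_{r<\tau_j<t}\psi_j(W_{\tau_j})},$$
$$G^\psi(s,z;t,w)=\mathbb E\Big[\sum_{\tau_k<s\wedge t}\mathcal E^\psi_{\tau_k}R_{\psi_k}(Z_{\tau_k},W_{\tau_k})-\mathbf 1_{s<t}\frac{\mathcal E^\psi_s}{z-W_s}\Big].\tag{10}$$

**Lemma 5.** *Let $s,t\in\mathcal T$. For arbitrary $\psi_k\in\mathcal{LP}$, the function $G^\psi(s,z;t,\mathrm ie^v)$ is entire in $v$. It is jointly continuous in $(\psi,z,v)\in\mathcal{LP}^{l+1}\times\mathbb R^*\times\mathbb C$.*

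*Proof.* The function $R_g(z,w)$ is bounded when $g$ lies in a compact subset of $\mathcal{LP}$, $z$ lies in a bounded subset of $\mathbb C$, and $w\in\mathrm i\mathbb R$. To see this, use $|g(w)|\ge1$, together with a bound on $g'$ when $|z-w|\le1$.

Define the semigroup
$$\mathsf P_\varepsilon^*h(w)=\mathbb E\big[e^{X'_\varepsilon+m\varepsilon}\,h(we^{X'_\varepsilon+m\varepsilon})\big].$$
Choose $\varepsilon>0$ so that $[t-\varepsilon,t)$ contains neither $s$ nor any $\tau_k$. The Markov property gives $G^\psi=\mathsf P^*_\varepsilon h$, for a function $h$ that is bounded on $\mathrm i(0,\infty)$, uniformly for $(\psi,z)$ in compact sets. By dominated convergence, $h(w)$ is continuous in $(\psi,z)$. In the variable $v$, the operator $\mathsf P^*_\varepsilon$ is convolution with a Gaussian. Both claims follow. ∎

So we may define $K^\psi=\pi^{-1}\operatorname{Im}G^\psi$ at real $w$, as in Theorem 2.

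**Proposition 6.** *For simple polynomials $\psi_k$, the zeros of $\Phi_t$, $t\in\mathcal T$, are determinantal with kernel $K^\psi$.*

*Proof.* **Operators.** Let $\mathsf I_kg$ be the Lagrange interpolation polynomial of $g$ at the zeros of $\psi_k$, and let
$$\mathsf D_kg=(g-\mathsf I_kg)/\psi_k.$$
If $\tau_j,\dots,\tau_k$ are the insertion times in the open interval $(r,t)$, put
$$\mathsf Q_{r,t}=\mathsf P_{\tau_j-r}\mathsf D_j\mathsf P_{\tau_{j+1}-\tau_j}\cdots\mathsf D_k\mathsf P_{t-\tau_k},\qquad\mathsf U_{r,t}=\mathsf P^{-1}_{t-\tau_k}\psi_k\cdots\mathsf P^{-1}_{\tau_{j+1}-\tau_j}\psi_j\mathsf P^{-1}_{\tau_j-r}.$$
Since $\mathsf D_k(\psi_kg)=g$, the product $\mathsf Q_{r,t}\mathsf U_{r,t}$ is the identity on polynomials.

The operators $\mathsf P$ and $\mathsf D$ preserve polynomials and are continuous on $C_b^\infty(\mathbb R)$. Also, $p_t(z,y)$ is $|y|^{-1}$ times a Schwartz function of $z/y$. Hence $\mathsf Q_{r,t}$ acts on $C_c^\infty(\mathbb R^*)$ through a smooth kernel.

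**A dual basis.** List all inserted zeros, including those of $\psi_0$, as $\zeta_1,\dots,\zeta_N$, with insertion times $\sigma_1,\dots,\sigma_N$. Let $\ell_a$ be the Lagrange basis polynomial of $\zeta_a$ among the zeros inserted at $\sigma_a$. Put $g_a=\mathsf U_{\sigma_a,T}\ell_a$, a polynomial of degree less than $N$. Then, for $s\in\mathcal T$,
$$\mathsf Q_{s,T}g_b=\mathbf 1_{s>\sigma_b}\mathsf U_{\sigma_b,s}\ell_b,\qquad(\mathsf Q_{\sigma_a,T}g_b)(\zeta_a)=\delta_{ab}.\tag{11}$$
Indeed, the operator $\mathsf D$ at time $\sigma_b$ kills $\ell_b$, which settles the times before $\sigma_b$. If $\sigma_a=\sigma_b$, the value is $\ell_b(\zeta_a)$. If $\sigma_a=\tau_k>\sigma_b$, then $\mathsf Q_{\sigma_a,T}g_b$ has the factor $\psi_k$, which vanishes at $\zeta_a$. In particular, the $g_a$ form a basis of the polynomials of degree less than $N$.

**The generating functional.** Take $\chi_t\in C_c^\infty(\mathbb R^*)$ for $t\in\mathcal T$. Let $\mathsf Q^\chi$ be $\mathsf Q$ with multiplication by $1+\chi_t$ inserted at each observation time.

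Let $r$ be neither an insertion time nor an observation time, and condition on the zeros $z_1,\dots,z_n$ at time $r$. We claim that the conditional expectation of $\prod_{t\in\mathcal T,\,t>r}\prod_i(1+\chi_t(z_i(t)))$ is
$$\frac c{\Delta(z)}\det\begin{bmatrix}(\mathsf Q^\chi_{r,T}g_b)(z_i)\\[2pt](\mathsf Q^\chi_{\sigma_a,T}g_b)(\zeta_a)\end{bmatrix},$$
where $c$ depends on neither $z$ nor $\chi$. The columns are indexed by $b\le N$. The rows are indexed by $i\le n$ and by those $a$ with $\sigma_a>r$.

At $r=T$ this is the Vandermonde identity. Going backward in time, the claim is preserved at each of three kinds of step.

* Over a free interval, use (9) and the antisymmetry and multilinearity of the determinant.
* At an observation time $t$, row $i$ is multiplied by $1+\chi_t(z_i)$.
* At $\tau_k$, the Vandermonde determinant of the enlarged configuration is a constant times $\Delta(z)\prod_i\psi_k(z_i)$. Subtract from row $i$ the rows of the new zeros, with weights $\ell_a(z_i)$, and divide by $\psi_k(z_i)$. This applies $\mathsf D_k$.

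Now define, for $s,t\in\mathcal T$,
$$\mathbf Q=(\mathbf 1_{s<t}\mathsf Q_{s,t}),\qquad\mathbf M(s,z;b)=(\mathsf Q_{s,T}g_b)(z),\qquad\mathbf B(a;t,y)=\mathbf 1_{\sigma_a<t}\mathsf Q_{\sigma_a,t}(\zeta_a,y).$$
Take $r\downarrow0$, expand in $\chi$ and use (11). Setting $\chi=0$ fixes the constant, and we get
$$\mathbb E\prod_{t,i}\big(1+\chi_t(z_i(t))\big)=\det\big(I+\mathbf B\chi(I-\mathbf Q\chi)^{-1}\mathbf M\big)=\det\big(I+(\mathbf{MB}-\mathbf Q)\chi\big).$$
The last step uses $\det(I-\mathbf Q\chi)=1$. All kernels here are smooth and can be restricted to compact intervals, so they are trace class. The process is therefore determinantal, with kernel operators
$$\mathsf K_{s,t}=\sum_{\tau_k<s\wedge t}\mathsf U_{\tau_k,s}\,\mathsf I_k\,\mathsf Q_{\tau_k,t}-\mathbf 1_{s<t}\mathsf Q_{s,t}.$$

**The Cauchy transform.** Let $c_w(y)=1/(y-w)$. The function $R_{\psi_k}(\cdot,w)$ is a polynomial of degree less than $\deg\psi_k$ that agrees with $c_w$ at the zeros of $\psi_k$. Hence
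$$\mathsf I_kc_w=R_{\psi_k}(\cdot,w),\qquad\mathsf D_kc_w=\frac{c_w}{\psi_k(w)}.$$
Also $\mathsf P_rc_w=\mathbb E[\xi\,c_{w\xi}]$, where $\xi=e^{X'_r+mr}$. For imaginary $w$, iterating these identities gives
$$\mathsf Q_{r,t}c_w=\mathbb E\Big[\frac{W_r}w\prod_{r<\tau_j<t}\psi_j(W_{\tau_j})^{-1}\,c_{W_r}\Big].$$
Similarly, $\mathsf U_{r,s}g(z)=\mathbb E\big[g(Z_r)\prod_{r<\tau_j<s}\psi_j(Z_{\tau_j})\big]$. Therefore
$$(\mathsf K_{s,t}c_w)(z)=G^\psi(s,z;t,w).$$
Both sides are holomorphic in $w$, so this holds throughout the upper half-plane.

The functional $g\mapsto(\mathsf K_{s,t}g)(z)$ is real and continuous on $C_b^\infty$. For $\chi\in C_c^\infty(\mathbb R^*)$, the Poisson integrals $\pi^{-1}\int\chi(y)\operatorname{Im}c_{y+\mathrm i\varepsilon}\,dy$ converge to $\chi$ in that space as $\varepsilon\downarrow0$. By Lemma 5, the kernel of $\mathsf K_{s,t}$ is thus $K^\psi$. ∎

## 5. The limit of the kernels

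On the real $w$-axis the expectation (3) generally diverges. The next lemma transfers bounds from the imaginary axis to the real axis, uniformly in the grid.

**Lemma 7.** *Let $r_0<r_1<\dots<r_l<t$. Let functions $h_r$ on $\mathbb R$ evolve by the standard heat semigroup $\mathsf H$ between these times. Just after $r_k$, $k\ge1$, let $h$ jump to $h+\alpha_kh+\omega_k$, where $\alpha_k,\omega_k$ are entire. Suppose there are numbers $c_k\ge0$ with $\sum c_k\le C$ such that:*

* *on $\mathbb R$, $|h_r(v)|\le Ce^{C|v|}$ and $|\alpha_k(v)|+|\omega_k(v)|\le Cc_ke^{C|v|}$;*
* *on each disc $|v|\le R$, $|\alpha_k|+|\omega_k|\le C_Rc_k$.*

*Then $h_t$ is entire. On each compact set it is bounded by a constant depending only on that set, $t-r_0$, $C$ and the $C_R$.*

*Proof.* Take $r_0=0$. Each $h_r$ with $r>0$ is entire. Fix $R$ and let
$$\Omega_r=\big\{v:|\operatorname{Im}v|\le\min\big(Rr,\tfrac12(R-|\operatorname{Re}v|)\big)\big\}.$$
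Suppose $g$ is entire, $|g|\le1$ on $\Omega_r$, and $|g(v)|\le e^{2C|v|}$ on $\mathbb R$. We claim that
$$|\mathsf H_\varepsilon g|\le C'\quad\text{on }\Omega_{r+\varepsilon},\qquad0<\varepsilon\le t,\tag{12}$$
with $C'=C'(R,C,t)$.

Let $v=a+\mathrm ib\in\Omega_{r+\varepsilon}$, say with $b\ge0$. Move the contour of integration from $\mathbb R$ to the graph of
$$\gamma(u)=\min\big(b,\,Rr,\,\tfrac12(R-|u|)_+\big).$$
This graph lies in $\Omega_r\cup\mathbb R$. The function $\gamma$ is $\frac12$-Lipschitz, and $0\le b-\gamma(a)\le R\varepsilon$. Hence $(b-\gamma(u))^2\le2R^2\varepsilon^2+\frac12(u-a)^2$. So on the contour the heat kernel has modulus at most
$$(2\pi\varepsilon)^{-1/2}\exp\Big(R^2\varepsilon-\frac{(u-a)^2}{4\varepsilon}\Big).$$
This proves (12). For $r=0$ the contour does not move, so $g$ need not be analytic.

With $h_{r_k}$ denoting the value before the jump, Duhamel's formula reads
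$$h_r=\mathsf H_rh_0+\sum_{0<r_k<r}\mathsf H_{r-r_k}(\alpha_kh_{r_k}+\omega_k).$$
By (12), $\nu(r)=\sup_{\Omega_r}|h_r|$ satisfies
$$\nu(r)\le C''+C''\sum_{0<r_k<r}c_k\big(1+\nu(r_k)\big).$$
The discrete Gronwall lemma bounds $\nu(t)$. As $R\to\infty$, the sets $\Omega_t$ exhaust $\mathbb C$. ∎

Fix data $(\theta,\varphi,A,q)$. For each $n$, choose a grid in $[0,T)$ that avoids $\mathcal T$ and has mesh at most $1/n$. Put $a_k=A(\tau_k)-A(\tau_{k-1})$ and $\varepsilon_k=\tau_k-\tau_{k-1}$, and set
$$\psi_0^*=\varphi,\qquad\psi_k^*(z)=\exp\big(-a_kz-\tfrac12q\varepsilon_kz^2\big)\quad(k\ge1).$$
Let $G_n$ be (10) for these functions, and let $K_n$ be the corresponding kernel.

**Proposition 8.** *Theorem 2(a) holds, and $K_n\to K$ locally uniformly on $(\mathcal T\times\mathbb R^*)^2$.*

*Proof.* For $k\ge1$,
$$R_{\psi_k^*}(z,w)=\Big(a_k+q\varepsilon_k\frac{z+w}2\Big)\int_0^1e^{p\,a_k(w-z)+p\,q\varepsilon_k(w^2-z^2)/2}\,dp.\tag{13}$$

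*Convergence on the imaginary axis.* Let $z_n\to z\in\mathbb R^*$. For $r\ge0$, let $\tau_k=\tau(r)$ be the first grid point strictly after $r$. By (13), the terms $k\ge1$ in (10) form an integral against $dA(r)$ and $dr$ of expressions evaluated at $\tau(r)$.

Fix $r$ and let $n\to\infty$. Then $\tau(r)\to r$ from above, and $a_k\to dA(\{r\})$. For $t\in\mathcal T$, the condition $\tau(r)<t$ is eventually equivalent to $r<t$. Hence, pathwise,
$$\mathcal E_0^{\psi^*}\to\mathcal E_0,\qquad\mathcal E_s^{\psi^*}\to\mathcal E_s\ \ (s<t),\qquad\mathcal E^{\psi^*}_{\tau(r)}\to\mathcal E_r\,e^{dA(\{r\})(Z_r-W_r)}.$$
The last limit, multiplied by the limit of the integral in (13), is $\bar{\mathcal E}_r$. All integrands are bounded by $C(1+\sup_r|W_r|)^2$, which is integrable. Therefore
$$G_n(s,z_n;t,w)\to G(s,z;t,w)\qquad\text{for }w\in\mathrm i(0,\infty).$$

*Uniform bounds.* Define $\mathsf U$ on entire functions by its expectation formula. As a function of $w$, we have $G_n=h_t-\mathbf 1_{s<t}\tilde h_t$. Here $h$ and $\tilde h$ evolve by $\mathsf P^*$ between grid points, starting from
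$$h_0(w)=\big(\mathsf U_{0,s}R_\varphi(\cdot,w)\big)(z),\qquad\tilde h_s(w)=\frac1{z-w}.$$
At $\tau_k$, both are multiplied by $1+\alpha_k=1/\psi_k^*$. The function $h$ then also gains
$$\omega_k(w)=\mathbf 1_{\tau_k<s}\big(\mathsf U_{\tau_k,s}R_{\psi_k^*}(\cdot,w)\big)(z).$$

Let $c_k=|a_k|+\varepsilon_k$, and let $z$ range over a compact subset of $\mathbb R^*$. The sums $\sum_kc_k$ are bounded in $n$. By (13), $|\alpha_k|+|\omega_k|$ is $O(c_k)$ on compact subsets of the $w$-plane, and at most $Cc_k(1+|w|)^2$ on $\mathrm i\mathbb R$. On $\mathrm i\mathbb R$ we also have $|1/\psi_k^*|\le1$, and the starting functions are bounded. It follows that $|h_r|$ and $|\tilde h_r|$ are at most $C(1+|w|)^2$ on $\mathrm i(0,\infty)$.

By the Cameron–Martin formula, $e^{(m+1)v+m^2r/2}h_r(\mathrm ie^v)$ evolves by the standard heat semigroup, and likewise for $\tilde h$. Lemma 7 therefore bounds $G_n(s,z;t,\mathrm ie^v)$ on compact subsets of $\mathbb R^*\times\mathbb C$, uniformly in $n$.

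By Vitali's theorem, the limit is entire in $v$, and the convergence is locally uniform in $v$. This holds along every sequence $z_n\to z$. So the convergence is locally uniform in $(z,v)$, and the limit is continuous. ∎

## 6. Proof of Theorem 2(b) and (c)

For each $n$, choose simple polynomials $\psi_k$ close to the $\psi_k^*$. By Lemma 5, every sufficiently close choice gives $|K^\psi-K_n|\le1/n$ for $1/n\le|z|,|y|\le n$. Let $\Phi^n$ be the resulting insertion process. By Propositions 6 and 8, its zeros are determinantal, with kernels converging locally uniformly to $K$.

In particular, every moment of the number of zeros in a compact set is bounded in $n$. By uniform integrability, any limit in law of these point processes is determinantal with kernel $K$. It remains to identify the limit.

### Part (b)

Here $q=0$ and $a_k\ge0$. For $k\ge1$, take $\psi_k=\prod_j(1-b_jz)$, with distinct $b_j\in(0,1/n]$ of sum $a_k$. These polynomials approach $\psi_k^*$ as $\max_jb_j\to0$. Take $\psi_0$ from a finite configuration of distinct positive points close to $x(0)$ in $\ell^1$.

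The reciprocal zeros of $\Phi^n$ then form the fed system $x^n$ of §3, Step 1. By Lemma 4, it converges in probability to the given solution $x$, in $\ell^2$. This implies vague convergence of the point configurations on $\mathcal T\times\mathbb R^*$. ∎

### Part (c)

Write $b=\operatorname{Im}\mathfrak s$ and $\Phi_t=\mathfrak{hp}_{t/2}$. For $g\in\mathcal{LP}$ and a finite vector $v$ of distinct nonzero reals, put
$$\mathcal H(g,v)=\prod_jg(\mathrm iv_j)^{-1},\qquad\gamma(g)=-g'(0),\qquad\delta(g)=-(\log g)''(0).$$
We use three facts from [AL, §1.3 and §2.1], written here at half speed.

1. The bounded continuous functions $\mathcal H(\cdot,v)$ determine probability laws on $\mathcal{LP}$.
2. The sets $\{\gamma^2+\delta\le R\}$ are compact in $\mathcal{LP}$.
3. Let $v(\cdot)$ be an independent copy of the free dynamics, with $\theta=-2\operatorname{Re}\mathfrak s$, started at $v$. Then
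$$\mathbb E[\mathcal H(\Phi_t,v)\mid\mathcal F_s]=\mathbb E_v\Big[e^{\int_0^{t-s}\sum_j(\mathrm ibv_j(r)-v_j(r)^2/2)\,dr}\,\mathcal H(\Phi_s,v(t-s))\Big].\tag{14}$$

The free dynamics satisfies the same duality without the exponential factor. To check this, let $g(z)=\prod_i(1-x_iz)$ and $y_{ij}=\mathrm ix_iv_j/(1-\mathrm ix_iv_j)$. The free generator in $x$, applied to $\mathcal H(g,v)$, gives
$$\mathcal H\cdot\Big[\frac\theta2\sum_{i,j}y_{ij}+\frac12\sum_i\Big(\sum_jy_{ij}\Big)^2+\frac12\sum_j\Big(\sum_iy_{ij}\Big)^2\Big].$$
This expression is bounded and symmetric under exchanging $x$ and $v$. The duality theorem [EK, §4.4] therefore applies.

Choose the simple polynomials so that, in addition, on $|z|\le n$,
$$|\psi_0-\varphi|\le1/n,\qquad|\psi_k/\psi_k^*-1|\le\varepsilon_k/n\quad(k\ge1).$$
Let $s<t$ lie in $\{0\}\cup\mathcal T$, and start $\Phi^n$ at time $s$ from simple polynomials $g_n\to g\in\mathcal{LP}$. Applying the free duality on each grid interval gives
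$$\mathbb E\,\mathcal H(\Phi^n_t,v)=\mathbb E_v\Big[\prod_{s<\tau_k<t}\mathcal H(\psi_k,v(t-\tau_k))\;\mathcal H(g_n,v(t-s))\Big].$$
The product is bounded by $1$. Up to a factor $1+o(1)$, it is the exponential of a Riemann sum for the integral in (14). So the expectation converges to the right side of (14) with $\Phi_s=g$.

For tightness, note that $\gamma=\sum x_i$ and $\delta=\sum x_i^2$ for a polynomial. The free generator maps $\gamma^2+\delta$ to $(1+\theta)(\gamma^2+\delta)$. Both $\gamma$ and $\delta$ are additive under products, and Cauchy's estimates give $|\gamma(\psi_k)|+\delta(\psi_k)\le C\varepsilon_k$ for $k\ge1$. Thus each insertion multiplies $1+\gamma^2+\delta$ by at most $1+C\varepsilon_k$. Hence $\mathbb E[(\gamma^2+\delta)(\Phi^n_t)]$ is bounded in $n$.

By facts 1 and 2, the transition laws of $\Phi^n$ from $g_n$ converge weakly to that of $\Phi$ from $g$, whenever $g_n\to g$. The Markov property, Skorokhod's representation and induction over $\mathcal T$ now give convergence in law of $(\Phi^n_t)_{t\in\mathcal T}$ to $(\Phi_t)_{t\in\mathcal T}$. By Hurwitz's theorem, the zero configurations converge too. ∎
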